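\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\Om}{\Omega}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Bergman spaces without bounded projections]{Bergman spaces without bounded projections on pseudoconvex domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $p_0>2$ and $n\ge4$ we construct a bounded pseudoconvex domain in $\C^n$ with smooth real-algebraic boundary whose Bergman spaces $A^p$, $p_0\le p<\infty$, are not isomorphic to complemented subspaces of Banach lattices. Thus no projection of $L^p$ onto $A^p$ is bounded, and $A^p$ has no unconditional basis. Moreover, the $L^p$-$L^q$ estimates for Toeplitz operators with symbol $K^{-\alpha}$ fail by a power, whichever reproducing kernel is used. The domain is strongly pseudoconvex except at one point, which is $h$-extendible.
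\end{abstract}

\maketitle

\section{Introduction}

For a bounded domain $\Om\subset\C^n$, write $A^p(\Om)$ for the space of holomorphic functions in $L^p(\Om)$, $P$ for the Bergman projection and $K$ for the Bergman kernel on the diagonal. Much of the function theory in $A^p$ rests on $L^p$ estimates for $P$ and for the Bergman-Toeplitz operators $T_\psi f=P(\psi f)$. On strongly pseudoconvex domains, \v Cu\v ckovi\'c and McNeal \cite{CM} found how much integrability is gained when $\psi$ decays at the boundary, and Abate, Raissy and Saracco \cite{ARS} showed that their exponents are sharp. These results were then carried over to weakly pseudoconvex domains.

\begin{theorem}[Khanh, Liu and Thuc \cite{KLT}]\label{thm:KLT}
Let $\Om\subset\C^n$ be a smooth bounded pseudoconvex domain of finite type. Suppose that $n=2$, or that $\Om$ is convex or decoupled, or that its Levi form has comparable eigenvalues or at most one degenerate eigenvalue. For $1<p\le q<\infty$, the operator $T_{K^{-\alpha}}:L^p(\Om)\to L^q(\Om)$ is bounded exactly when $\alpha\ge\frac1p-\frac1q$.
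\end{theorem}

See \cite{KT} for weighted versions, \cite{CD} for locally diagonalizable Levi forms, and \cite{Ze} for a survey. The proofs use pointwise estimates of the Bergman kernel, and these depend on the additional geometric hypotheses. One would like to know whether finite type alone is enough. The authors of \cite{KLT} name the $h$-extendible domains of Yu \cite{Yu} as a possible next case.

This question has a more basic form, in which the Bergman projection plays no special role. When $P$ is unbounded, another reproducing kernel can often replace it. This happens for $p=1$ on the ball \cite{FR}, and for $1<p<\infty$ on monomial polyhedra \cite{CE}. In the classical cases such kernels also yield an isomorphism of $A^p$ with $\ell^p$ \cite{LP} and atomic decompositions \cite{CR}. Does every pseudoconvex domain of finite type have \emph{some} reproducing kernel with $L^p$ estimates, at least with an arbitrarily small loss? Neither the irregularity of $P$ on worm domains \cite{BS} nor Du's recent finite type counterexample to sup-norm estimates for $\bar\partial$ \cite{Du} decides this.

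We show that the answer is negative. Let $\delta$ be the distance to the boundary, and let $A^p_\sigma(\Om)$ be the space of holomorphic functions in $L^p(\Om,\delta^\sigma dV)$. An operator \emph{factors through a Banach lattice} if it is a composition of bounded linear maps $X\to Z\to Y$ with $Z$ a complex Banach lattice.

\begin{theorem}\label{thm:main}
Let $p_0>2$ and $n\ge4$. There is a smooth bounded pseudoconvex domain $\Om\subset\C^n$ of finite type with the following properties.
\begin{enumerate}
\item[(a)] It has a plurisubharmonic polynomial defining function.
\item[(b)] It is strongly pseudoconvex except at one boundary point. In affine coordinates $(z,z',\zeta)\in\C^3\times\C^{n-4}\times\C$ centred there, the defining function is
\[
-2\Re\zeta+|z|^{2d+2}+|z'|^2+O(|\zeta|^2)
\]
for an integer $d$. In particular $\Om$ is $h$-extendible.
\item[(c)] For each $p\in[p_0,\infty)$ there is $\eta>0$ such that the inclusion $A^p_{-\eta}(\Om)\to A^p_\eta(\Om)$ does not factor through a Banach lattice.
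\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $\Om$ be the domain constructed for Theorem~\ref{thm:main}, and let $p_0\le p<\infty$.
\begin{enumerate}
\item $A^p(\Om)$ is not isomorphic to a complemented subspace of a Banach lattice. Hence there is no bounded projection of $L^p(\Om)$ onto $A^p(\Om)$. The space $A^p(\Om)$ has no unconditional basis, and no atomic decomposition with a bounded linear coefficient map into $\ell^p$.
\item There is $\varepsilon>0$ with the following property. If $B$ is any linear map from $L^p(\Om)$ to the holomorphic functions which reproduces $A^p(\Om)$, then $f\mapsto B(K^{-\alpha}f)$ is not bounded from $L^p(\Om)$ to $L^q(\Om)$ for $0\le\alpha\le\varepsilon$ and $q\ge p-\varepsilon$.
\item If $n\ge5$, the Hardy space $H^p(\Om)$ is not isomorphic to a complemented subspace of a Banach lattice either.
\end{enumerate}
\end{corollary}

So Theorem~\ref{thm:KLT} cannot be extended to $h$-extendible domains even if one is free to change the kernel and to lose a little in the exponents. Our domain depends on $p_0$, and we do not settle the cases $n=3$ or $p<2$.

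Here is the idea. Near its weakly pseudoconvex point, $\Om$ contains very thin neighbourhoods of a union of complex planes. On each plane the main term of the defining function is $|\ell|^{2d}$ for a linear form $\ell$. Where two planes meet, their forms have the same modulus but may differ by a phase. A homogeneous polynomial of degree $M$ and of small norm must be close, on each plane, to a power of $\ell$ times a polynomial of bounded degree. The pieces fit together only if the $M$-th powers of the phases lie close to a certain real hypersurface. That hypersurface is curved, so the admissible degrees imitate the integer points of a paraboloid. The discrete restriction theorem of Bourgain and Demeter \cite{BD} then rules out a lattice structure. The non-torsion phases play a role analogous to that of the non-torsion line bundle in Zariski's example \cite{Za}.

We construct $\Om$ in \S\ref{S2}, localise to the planes in \S\ref{S3}, and prove Theorem~\ref{thm:main} and Corollary~\ref{cor} in \S\ref{S4}. The proof uses a test for lattice factorisation, Theorem~\ref{thm:test}, which is given in \S\ref{S5}.

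\medskip
\noindent{\bf Notations:} A \emph{form} is a homogeneous holomorphic polynomial. The positive constants $C,c$ may change from line to line. They depend on the domain and on $p,\sigma$, but not on the large parameters $N,S,M,k$ below. The circle $\T=\R/2\pi\Z$ carries normalised measure, and $1/p+1/p'=1$.

\section{Construction of the domain}\label{S2}

Fix positive integers $r$ and $a$ such that
\[
\frac{2(r+2)}r<p_0,\qquad \theta:=1+\frac1a<\frac{p_0}2,
\]
and put $m=2r+2$. Choose distinct real numbers $x_1,\dots,x_m$ such that the unimodular numbers $u_j=(x_j+i)/(x_j-i)$ satisfy $|u_1^{h_1}\cdots u_m^{h_m}-1|\ge c|h|^{-m-1}$ for all $h\in\Z^m\setminus\{0\}$. Almost every choice will do. Write $u^\beta=(u_1^\beta,\dots,u_m^\beta)$. Then for $0<y<1/2$,
\begin{equation}\label{eq:dense}
\text{any $\lceil y^{-C}\rceil$ consecutive powers $u^\beta$ are $y$-dense in the $m$-torus.}
\end{equation}
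Indeed, by Fourier expansion, the average of a smooth bump of radius $y$ and integral one over $J$ consecutive powers is $1+O(y^{-2m-1}/J)$.

On $\C^3$ define
\[
L_0=z_3,\quad \ell_0=z_1+iz_2,\qquad L_j=z_1-x_jz_2+x_j^2z_3,\quad \ell_j=z_1-iz_2\quad(1\le j\le m).
\]
Let $V_j=\{L_j=0\}$, $V=V_0\cup\dots\cup V_m$ and $F=L_0\cdots L_m$. Any three of the $L_j$ are linearly independent. The line $V_j\cap V_l$ is spanned by $v_{jl}=v_{lj}$, where $v_{0j}=(x_j,1,0)$ and $v_{jl}=(x_jx_l,x_j+x_l,1)$ for $j,l\ge1$. Hence
\begin{equation}\label{eq:unit}
|\ell_j(v_{jl})|=|\ell_l(v_{jl})|\ne0\quad(j\ne l),\qquad \frac{\ell_0(v_{0j})}{\ell_j(v_{0j})}=u_j\quad(j\ge1).
\end{equation}
We parametrise the affine line $V_j\cap\{\ell_j=1\}$ by $\gamma_j(s)=e_j'+se_j$, $s\in\C$, taking $e_0=(-i,1,0)$. It meets $V_l$ at a parameter $s=s_{jl}$.

\begin{lemma}\label{lem:glue}
Suppose forms of the same degree are given on some of the planes $V_j$ and agree on the lines of intersection. Then they are the restrictions of a form on $\C^3$.
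\end{lemma}

\begin{proof}
Add one plane at a time. On the new plane, the difference between the given form and the form already constructed vanishes on the distinct lines cut out by the earlier planes. So it is divisible by the product of the earlier $L_j$. Extend the quotient to a form on $\C^3$.
\end{proof}

\begin{proposition}\label{prop:Phi}
For every sufficiently large integer $d$ there is a plurisubharmonic real polynomial $\Phi\ge0$ on $\C^3$ such that $\Phi(\tau z)=|\tau|^{2d}\Phi(z)$ for $\tau\in\C$, and $\Phi=|\ell_j|^{2d}$ on $V_j$ for each $j$.
\end{proposition}

\begin{proof}
Put $c_{jl}=\ell_j(v_{jl})/\ell_l(v_{jl})$. Let $\ell_{jl}$ be the linear form equal to $\ell_j$ on $V_j$ and to $c_{jl}\ell_l$ on $V_l$, so that $\ell_{jl}=c_{jl}\ell_{lj}$. For large $d$ there are forms $h_j$ of degree $d$ with
\[
h_j=\ell_j^d\ \text{ on }V_j,\qquad h_j-\ell_{jl}^d\in(L_j,L_l)^{20}\ \text{ for all }l\ne j.
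\]
To obtain them, write $h_j=\ell_j^d+L_jb_j$ and require $b_j$ to have the same $20$-jet as $(\ell_{jl}^d-\ell_j^d)/L_j$ at each of the finitely many points $[v_{jl}]\in\mathbb P^2$. It follows that $h_j-c_{jl}^dh_l\in(L_j^{10},L_l^{10})$. So for $j<l$ there is a form $h_{jl}$ congruent to $h_j$ modulo $L_j^{10}$ and to $c_{jl}^dh_l$ modulo $L_l^{10}$.

In $\mathbb P^2\times\mathbb P^2$, with coordinates $(z,z^*)$, let $Y_j$ be the subscheme with ideal $(L_j(z),L_j(z^*))^{10}$. Let $Y=\bigcup Y_j$, which does not depend on $d$. No three of the $Y_j$ meet, so the open sets $O_{jl}$ obtained by deleting all of them except $Y_j$ and $Y_l$ form a cover. On $O_{jl}$ consider $h_{jl}(z)\bar h_{jl}(z^*)$, where the bar conjugates coefficients. Since $|c_{jl}|=1$ and the $L_j$ are real, this restricts to $h_j\bar h_j$ on $Y_j$ and to $h_l\bar h_l$ on $Y_l$. We have thus defined a section of $\mathcal O(d,d)$ on $Y$. By Serre's vanishing theorem \cite{Se}, for large $d$ every such section comes from a polynomial $\Phi_0(z,z^*)$ of bidegree $(d,d)$.

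Let $\Phi_1(z)=\Re\Phi_0(z,\bar z)$. Then $\Phi_1-|h_j|^2$ vanishes to order $10$ on $V_j$. On the unit sphere we have $|F|\ge c\min_j|L_j|^2$, so the complex Hessian of $\Phi_1$ there is bounded below by
\[
-C\min_j|L_j|^8\ge-C|F|^4.
\]
Now let $\Theta=|F|^2|z|^{2(d-m-1)}$. At $|z|=1$, its complex Hessian on a vector $X=\tau z+X'$ with $X'\perp z$ equals
\[
|\tau d\cdot F+\partial F(X')|^2+(d-m-1)|F|^2|X'|^2\ge c|F|^4|X|^2.
\]
By homogeneity, $\Phi=\Phi_1+C\Theta$ is plurisubharmonic for large $C$. It is nonnegative by the sub-mean value inequality on complex lines through $0$.
\end{proof}

Next choose a product $H$ of $D$ linear forms, with $(p_0-2\theta)D\ge2m$, such that every $H\circ\gamma_j$ has degree $D$, has only simple zeros, and vanishes at all the points $s_{jl}$. It suffices to take one generic linear form vanishing at each $v_{jl}$, together with enough further generic linear forms. Put $G=F^aH^{a+1}$, fix $d>\deg G$ as in Proposition~\ref{prop:Phi}, and define on $\C^3\times\C$
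\begin{equation}\label{eq:rho}
\rho(z,w)=|w|^2-1+|1-w|^2\big(|G(z)|^2+\Phi(z)\big)+|1-w|^{2d+2}|z|^2+|z|^{2d+2}.
\end{equation}
Our domain is
\[
\Om_n=\{(z,z',w)\in\C^3\times\C^{n-4}\times\C:\rho(z,w)+|z'|^2<0\}.
\]

\begin{proposition}\label{prop:domain}
$\Om_n$ is a smooth bounded pseudoconvex domain of finite type which satisfies (a) and (b) of Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
The set $\Om_n$ is bounded. It is connected because its fibres over the disc $|w|<1$ are balanced. The radial derivative of the defining function in $(z,z')$ is positive unless $(z,z')=0$, and at such boundary points the $w$-derivative is nonzero. So the boundary is smooth. Every term of \eqref{eq:rho} is plurisubharmonic; here we use that $|1-w|^2\Phi(z)=\Phi((1-w)^{1/d}z)$ locally for $w\ne1$. The function $|w|^2+|z|^{2d+2}$ is strictly plurisubharmonic where $z\ne0$, and $|w|^2+|(1-w)^{d+1}z|^2$ is so where $w\ne1$. At the one remaining boundary point, $\zeta=1-w$ gives the expansion in (b). Its model is a convex domain of finite type, so this point is of finite type and $h$-extendible \cite{Yu}.
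\end{proof}

\section{Localisation to the planes}\label{S3}

From now on $\Om=\Om_4$, and $p\ge p_0$ and $\sigma\ge0$ are fixed. Since $|\rho|\approx\delta$, we may norm $A^p_\sigma(\Om)$ by $\|f\|_\sigma^p=\int_\Om|f|^p|\rho|^\sigma$.

We use a large real parameter $S$, an integer $M\ge S$, and $k=M^{C_1}$ with $C_1$ an integer. A quantity is called \emph{moderate} if it is $O(M^C)$ and \emph{negligible} if it is $O(M^Ck^{-c})$, with exponents independent of $C_1$. Only finitely many negligible quantities occur, and we fix $C_1\ge4$ so large that all of them are $O(1/M)$. All statements are for sufficiently large $S$.

Let $\kappa=(p-2\theta)D-2m\ge0$ and $\B=\{z\in\C^3:|z|<M^2\}$. Set
\[
\Psi(z)=\frac{pM}{2d}\Phi(z)+\Big|\frac zS\Big|^{2d+2},\qquad W=W_0e^{-\Psi},\qquad W_0=M^{1/2}S^{-pr-\kappa-2}e^{pM/2d}.
\]
The gradient of $\Psi$ is moderate on $2\B$. So there $W$ varies by a bounded factor on balls of radius $M^{-C}$. At a point $z=\ell\gamma_j(s)$ of $V_j$,
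\begin{equation}\label{eq:W}
|\ell|^{pM}W(z)=M^{1/2}S^{-pr-\kappa-2}\exp\big(-M\psi(|\ell|)-|z/S|^{2d+2}\big).
\end{equation}
Here $\psi(y)=p(y^{2d}-1)/(2d)-p\log y$ has its minimum $0$ at $y=1$, and $\psi''(1)>0$.

Define $t,\omega,\lambda>0$ by
\[
\frac{pk}2(St)^{2d+2}=1,\qquad\frac{pk}2\,\omega^2t^{2d}=\frac{pM}{2d},\qquad\frac{pk}2\,\omega^2t^{2\deg G}=\lambda^{-2a}.
\]
Up to moderate factors in both directions, $t$ and $\omega$ equal $k^{-1/(2d+2)}$. Since $d>\deg G$, the number $\lambda$ is negligible. These choices give
\begin{equation}\label{eq:scale}
\frac{pk}2\Big(\omega^2(|G|^2+\Phi)(tz)+|tz|^{2d+2}\Big)=\widetilde\Psi(z):=\Big(\frac{|F||H|^\theta}\lambda\Big)^{2a}(z)+\Psi(z).
\end{equation}
Finally put
\[
\mathcal T=\{z\in\B:|F||H|^\theta\le\lambda\},\qquad [f]^p=k^{-\sigma}\int_{\{\rho\le-1/k\}}|f|^p.
\]
Note that $[f]\le k^\eta\|f\|_{\sigma+\eta}$ for $\eta\ge0$. The goal of this section is the following proposition.

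\begin{proposition}\label{prop:loc}
There is a linear map $R:\mathcal O(\Om)\to\mathcal O(\B)$ with the following properties.
\begin{enumerate}
\item $\displaystyle\lambda^{-2}\int_{\mathcal T}|Rf|^pW\le C[f]^p$.
\item Let $g$ be a form of degree $M+\beta$, where $|\beta|\le M^{1/4}$, such that
\begin{equation}\label{eq:g}
|g(\gamma_j(s))|\le S^r(1+|s|/S)^m\quad\text{for all $j$ and $s$}.
\end{equation}
Then there is an entire function $f$ with $Rf=Hg$ on $V\cap\B$ and $\|f\|_{\sigma-\eta}\le Ck^{C\eta}$ for $0\le\eta\le1/2$.
\end{enumerate}
\end{proposition}

We first extend $g$ off the planes with good bounds. Let
\[
d\mu_\lambda=\lambda^{-2}|H|^p\exp\Big(-\tfrac12\big(|F||H|^\theta/\lambda\big)^{2a}\Big)\,dV.
\]

\begin{lemma}\label{lem:ext}
For $g$ as in Proposition~\ref{prop:loc}(2), there is a form $\tilde g$ of the same degree, equal to $g$ on $V$, such that $|\tilde g|^pW$ is moderate on $\B$ and $\int_\B|\tilde g|^pW\,d\mu_\lambda\le C$.
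\end{lemma}

\begin{proof}
\emph{Step 1: estimates on $V$.} Let $\mu$ be the measure on $V$ with density $|H|^{p-2\theta}|F/L_j|^{-2}$ on $V_j$. In the coordinates $z=\ell\gamma_j(s)$ it equals $|\ell|^{\kappa+2}m_j(s)\,dA(\ell)\,dA(s)$, with $m_j(s)=O(|s|^\kappa)$ at infinity. The function $m_j$ is locally integrable, because $H\circ\gamma_j$ vanishes at the simple zeros of $(F/L_j)\circ\gamma_j$ and $p>2\theta$. Use \eqref{eq:W} and \eqref{eq:g} and integrate in $s$ first. This gives
\begin{equation}\label{eq:onV}
\int_V|g|^pW\,d\mu\le CM^{1/2}\int_\C|\ell|^{p\beta+\kappa+2}\Big(1+\frac1{|\ell|}\Big)^Ce^{-M\psi(|\ell|)}\,dA(\ell)\le C,
\end{equation}
where the last step follows from Stirling's formula and $|\beta|\le M^{1/4}$. The same two formulas show that $|g|^pW$ is moderate on $V$.

\emph{Step 2: extension.} Call a holomorphic function $h$ \emph{controlled} on a set if $|h|^pW$ is moderate there. We work on balls about $0$, starting from $2\B$ and decreasing the radius by one a bounded number of times.

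Division by a linear form preserves control when the quotient is holomorphic. This follows from $\tau|h(0)|\le\max_{|\zeta|=\tau}|(\zeta-\zeta_0)h(\zeta)|$, applied on discs of radius $\tau=M^{-C}$ transversal to the zero set. Also, a controlled function on $V_j$ has a controlled extension to the ball. Indeed, the Ohsawa--Takegoshi theorem \cite{OT} gives an extension in $L^2$ with the plurisubharmonic weight $2\Psi/p$, at the cost of a constant times the radius of the ball. The sub-mean value inequality on balls of radius $M^{-C}$ then restores a pointwise bound.

So the induction in Lemma~\ref{lem:glue} produces a controlled holomorphic function equal to $g$ on $V$. Its homogeneous part $\tilde g$ of degree $M+\beta$ is also controlled, since $W(e^{i\vartheta}z)=W(z)$. By Cauchy's estimates, $\phi=|\tilde g|^pW$ has a moderate Lipschitz constant on the ball of radius $M^2+1$.

\emph{Step 3: the integral near $\{H=0\}$.} On the shell $\Sigma=\{1\le|z|\le2\}$ we have
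\[
\operatorname{vol}\{z\in\Sigma:|F|\le\tau,\ |H|\ge y\}\le C\tau^2\log(2+1/y).
\]
This is clear away from the lines $V_j\cap V_l$. Near such a line it follows from $|F|\approx|L_jL_l|$ and $|H|\le C\max(|L_j|,|L_l|)$. Consequently $\mu_\lambda(\Sigma\cap\{y\le|H|\le2y\})\le Cy^{p-2\theta}\log(2+1/y)$. So $\mu_\lambda(\Sigma\cap\{|H|\le y\})\le Cy^c$ for all $\lambda,y>0$, where we may take $c<1/D$. By homogeneity, $\mu_\lambda(\tau E)=\tau^{\kappa+4}\mu_{\lambda'}(E)$ for a suitable $\lambda'$. Summing over dyadic shells,
\[
\mu_\lambda(\B\cap\{|H|\le y\})\le CM^{2\kappa+8}y^c.
\]
Take $y=\lambda^{1/(8m+8\theta)}$. Then this set contributes a negligible amount to $\int\phi\,d\mu_\lambda$.

\emph{Step 4: the rest of the integral.} On $\B\cap\{|H|>y\}$ the distance to $\{H=0\}$ is at least $y^2$. Since $\{H=0\}$ contains the lines $V_j\cap V_l$, all but the smallest of the $|L_j|$ are at least $cy^2$ there. If the smallest is at least $\lambda^{1/2}$, then $|F||H|^\theta\ge c\lambda^{3/4}$, and the contribution is negligible.

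Otherwise write $z=x+L_j(z)\mathbf n_j$, with $x\in V_j$, $|L_j(z)|<\lambda^{1/2}$, and $\mathbf n_j$ a fixed vector. The moduli of $H$ and $F/L_j$ at $z$ are comparable with those at $x$, and $\phi(z)-\phi(x)$ is negligible. Integration in the variable $L_j$ bounds this part by $C\int_V\phi\,d\mu$ plus a negligible error. Now use \eqref{eq:onV}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
Choose $w_0$ with $|w_0|=1$ and $|1-w_0|=\omega$, and use the variable $\zeta=w\bar w_0$. For $h$ holomorphic near $\zeta=0$ let
\[
T[h]=\frac1{2\pi i}\oint h\,\zeta^{-2k-1}e^{k(\zeta-1)}\,d\zeta.
\]
Put $E=k^{(\sigma+3/2)/p}e^{k(\zeta-1)}$. Stirling's formula gives $T[E]\approx k^{(\sigma+3/2)/p-1/2}$. Since $(tz,0)\in\Om$ for $z\in\B$, we may define
\[
Rf(z)=c_0\frac{T[f(tz,\cdot)]}{T[E]},\qquad c_0=\Big(\frac{t^6\lambda^2}{W_0}\Big)^{1/p}.
\]

(1) Fix $z\in\mathcal T$, so that $\widetilde\Psi(z)$ is moderate. For $1\le y\le2$ put $h_y=(\widetilde\Psi(z)/p+y)/k$ and consider the circle
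\[
\zeta=(1-h_y)\zeta_1,\qquad\zeta_1=\tfrac1{10}+\tfrac9{10}e^{i\vartheta}.
\]
With $v=1-\Re\zeta_1\in[0,9/5]$ we have $|\zeta_1|^2=1-v/5$. Hence
\[
1-|\zeta|^2\ge2h_y-h_y^2+v/6,\qquad|\zeta-1|^2\le C(v+1/k).
\]
By \eqref{eq:scale}, $(|G|^2+\Phi)(tz)$ is at most a moderate multiple of $(k\omega^2)^{-1}$, which is negligible. Also $|1-w|\le\omega+|\zeta-1|$, and $k\omega^{2d+2}$ is moderate. Therefore each of the quantities
\[
(|1-w|^2-\omega^2)(|G|^2+\Phi)(tz),\qquad|1-w|^{2d+2}|tz|^2,\qquad h_y^2
\]
is at most a negligible multiple of $v+1/k$. Using \eqref{eq:scale} again, we get $\rho(tz,w)\le-1/k$ on the circle. As $\rho$ is subharmonic in $w$, the whole disc lies in the fibre of $\Om$. So $T$ can be computed on this circle, where
\[
|\zeta^{-2k-1}e^{k(\zeta-1)}|\le Ce^{kh_y-kv/2}\le Ce^{\Psi(z)/p}e^{-kv/2},
\]
because $(1-v/5)^{-1}\le e^{v/3}$.

The map $(y,\vartheta)\mapsto\zeta$ is injective with Jacobian $\approx1/k$. Averaging over $y$ and applying H\"older's inequality, we get
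\[
|T[f(tz,\cdot)]|\le Ce^{\Psi(z)/p}\,k^{1-\frac3{2p'}}\Big(\int_{\{w:\,\rho(tz,w)\le-1/k\}}|f(tz,w)|^p\,dA(w)\Big)^{1/p}.
\]
Divide by $T[E]$, take $p$-th powers and integrate over $\mathcal T$ to obtain (1).

(2) Let $f(tz,w)=c_0^{-1}E\cdot(H\tilde g)(z)$, so that $Rf=H\tilde g$. By homogeneity and Lemma~\ref{lem:ext}, $|H\tilde g(z)|\le(C+C|z|)^{CM}$. Also $c_0^{-1}\le e^{CM}$. Write $h=1-\Re\zeta$. On the part of $\Om$ where $h\ge k^{-1/2}$ we get $|f|\le e^{CM\log k-\sqrt k}\le1$.

Where $h<k^{-1/2}$, we have $|\zeta-1|^2\le2h$, so $|\zeta-1|/\omega$ is negligible. By \eqref{eq:rho} and \eqref{eq:scale},
\begin{equation}\label{eq:fibre}
0<-\rho(tz,w)\le2(h-h_z)-|\zeta-1|^2,\qquad pk\,h_z=(1-\varepsilon_k)\widetilde\Psi(z),
\end{equation}
with $\varepsilon_k$ negligible. If $z\notin\B$, then $\widetilde\Psi(z)\ge|z|^{d+1}$, and again $|f|\le1$. If $z\in\B$, then
\[
pk\,h_z\ge\Psi(z)-1+\tfrac12\big(|F||H|^\theta/\lambda\big)^{2a}.
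\]
By \eqref{eq:fibre}, the integral of $|E|^p|\rho|^\sigma$ over this part of the fibre is at most $Ce^{-pkh_z}$. Together with Lemma~\ref{lem:ext} this yields
\[
\|f\|_\sigma^p\le C+C\int_\B|\tilde g|^pW\,d\mu_\lambda\le C,\qquad\sup_\Om|f|^p\le k^{C_2}
\]
for some constant $C_2$. Splitting $\Om$ at $|\rho|=k^{-2C_2}$ gives $\|f\|^p_{\sigma-\eta}\le Ck^{2C_2\eta}$ for $0\le\eta\le1/2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{S4}

We begin with the hypersurface that governs the matching of the planes. We identify a form $h(z_1,z_2)$ of degree $r$ with the polynomial $h(x,1)$. Let
\[
Q_1(x)=\prod_{j\le r+2}(x-x_j),\qquad Q_2(x)=\prod_{j>r+2}(x-x_j),\qquad c_j=\frac{Q_2(x_j)}{Q_1'(x_j)}\quad(j\le r+2).
\]
By Lagrange interpolation, $y_1,\dots,y_{r+2}$ are the values at $x_1,\dots,x_{r+2}$ of a polynomial of degree at most $r$ if and only if
\begin{equation}\label{eq:lag}
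\sum_{j=1}^{r+2}\frac{y_j}{Q_1'(x_j)}=0.
\end{equation}
As $\deg Q_2=r$, the nonzero real numbers $c_j$ have sum zero. For $\xi\in\R^{r+2}$ let $U(\xi)=(e^{i\xi_1},\dots,e^{i\xi_{r+2}},1,\dots,1)\in\C^m$. For $\xi\in(0,2\pi)^{r+2}$ let
\[
\Delta(\xi)=\sum_{j=1}^{r+2}c_j\cot\frac{\xi_j}2=2i\sum_{j=1}^{r+2}\frac{c_j}{e^{i\xi_j}-1}.
\]

Choose a real polynomial $Q$ of degree at most $r$ with $Q(x_j)/Q_1'(x_j)>0$ for $j\le r+1$. After adding a small constant to $Q$, we may assume that $h_*=-(Q_2+iQ)/2$ does not vanish at $\pm i$. Define $\xi^0$ by $\cot(\xi_j^0/2)=Q(x_j)/Q_2(x_j)$. Then
\begin{equation}\label{eq:xi0}
\Delta(\xi^0)=0,\qquad h_*(x_j)=\frac{Q_2(x_j)}{e^{i\xi^0_j}-1}\quad(j\le r+2).
\end{equation}
As a function of its first $r+1$ variables, $\Delta$ has nonzero gradient and positive definite Hessian at $\xi^0$. Hence there are vectors $\mathbf y_0,\dots,\mathbf y_r$ such that, for small real $\tau_0,\dots,\tau_r$,
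\begin{equation}\label{eq:parab}
\Delta\Big(\xi^0+\sum_{j=0}^r\tau_j\mathbf y_j\Big)=\sum_{j=1}^r\tau_j^2-\tau_0+O\Big(|\tau_0|^{3/2}+\sum_{j=1}^r|\tau_j|^3\Big).
\end{equation}

For $f\in\mathcal O(\Om)$ and an integer $|\beta|\le M^{1/4}$, let $f_\beta$ be the homogeneous part of $Rf$ of degree $M+\beta+D$. Let $g_{\beta,j}(s)$ be the quotient in the Euclidean division of $f_\beta\circ\gamma_j$ by $H\circ\gamma_j$. Define
\[
\varphi_\beta(f)=\text{the coefficient of $s^r$ in }g_{\beta,0}.
\]

\begin{proposition}\label{prop:fun}
For every trigonometric polynomial $b=\sum_{|\beta|\le M^{1/4}}b_\beta e^{i\beta\vartheta}$,
\begin{equation}\label{eq:mult}
\Big|\sum b_\beta\varphi_\beta(f)\Big|\le C\|b\|_{L^{p'}(\T)}[f].
\end{equation}
Suppose moreover that $|u^{M+\beta-r}-U(\xi)|\le S^{-m}$ for some $\xi$ in a fixed small neighbourhood of $\xi^0$. Then:
\begin{enumerate}
\item $S|\Delta(\xi)|\,|\varphi_\beta(f)|\le C[f]$ for all $f$.
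\item If $S|\Delta(\xi)|\le1$, there is $f$ with $\varphi_\beta(f)=1$ and $\|f\|_{\sigma-\eta}\le Ck^{C\eta}$ for $0\le\eta\le1/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For \eqref{eq:mult} and (1) we may assume $[f]\le1$. Let
\[
\mathcal A=\{(\ell,s):\big||\ell|-1\big|\le M^{-1/2},\ S\le|s|\le2S\}.
\]
At the corresponding points $\ell\gamma_j(s)$ we have $|H|\approx S^D$ and $|F/L_j|\le CS^m$. So $\mathcal T$ contains discs of radius $c\lambda S^{-m-\theta D}$, transversal to $V_j$ and centred at these points. The sub-mean value inequality on these discs, Proposition~\ref{prop:loc}(1) and \eqref{eq:W} give
\begin{equation}\label{eq:mean}
\frac1{|\mathcal A|}\int_{\mathcal A}\Big|\ell^{-M}\frac{Rf}H(\ell\gamma_j(s))\Big|^p\,dA(\ell)\,dA(s)\le CS^{pr}.
\end{equation}
The coefficient of $\ell^\beta s^l$, $l\ge0$, in the Laurent expansion of the function inside the modulus is the coefficient $g_{\beta,j,l}$ of $s^l$ in $g_{\beta,j}$. For $\ell=|\ell|e^{i\vartheta}$ as in $\mathcal A$, the sum $\sum b_\beta\ell^{-\beta}$ differs from $b(-\vartheta)$ by at most $CM^{-1/2}\sum|\beta b_\beta|\le C\|b\|_{L^1}$. So Cauchy's formula and H\"older's inequality turn \eqref{eq:mean} into
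\begin{equation}\label{eq:coef}
\Big|\sum_\beta b_\beta g_{\beta,j,l}\Big|\le CS^{r-l}\|b\|_{L^{p'}}\qquad(l\ge0).
\end{equation}
The case $j=0$, $l=r$ is \eqref{eq:mult}.

\emph{Proof of (1).} Let $x$ lie in a fixed bounded part of one of the planes that make up $\{H=0\}$. Then $\mathcal T$ contains a polydisc centred at $x$, with radii $M^{-C}$ along this plane and $c\lambda^{1/\theta}$ across it. Hence $|Rf(x)|^pW(x)\le M^C\lambda^{2-2/\theta}$, which is negligible because $\theta>1$. By averaging over rotations, the same holds for $f_\beta$.

By \eqref{eq:W}, $1/W$ is moderate within distance $M^{-C}$ of each point where $\gamma_j$ meets $\{H=0\}$. At these points, therefore, $f_\beta$ and its derivatives along $\{H=0\}$ are negligible. As $H\circ\gamma_j$ has simple zeros, the remainder in the division that defines $g_{\beta,j}$ has negligible coefficients.

At $v=\gamma_j(s_{jl})$ exactly one factor of $H$ vanishes. So $df_\beta(v)=y\,dH(v)$ for some number $y$, up to a negligible error. Differentiating along $\gamma_j$ gives $g_{\beta,j}(s_{jl})=y$ up to a negligible error. Now $\gamma_l(s_{lj})=v/\ell_l(v)$, and $|\ell_l(v)|=1$ by \eqref{eq:unit}. By homogeneity we conclude that
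\begin{equation}\label{eq:match}
g_{\beta,j}(s_{jl})-\ell_l(v)^{M+\beta}g_{\beta,l}(s_{lj})\quad\text{is negligible.}
\end{equation}

Let $h_j$ be the form of degree $r$ on $V_j$ such that $h_j\circ\gamma_j$ is the Taylor polynomial of degree $r$ of $g_{\beta,j}$. By \eqref{eq:coef}, its coefficients are $O(S^r)$, and $g_{\beta,j}-h_j\circ\gamma_j=O(1/S)$ at the points $s_{jl}$. So for $j,l\ge1$, \eqref{eq:match}, \eqref{eq:unit} and the hypothesis on $\xi$ give
\[
h_j(v_{jl})=h_l(v_{jl})+O(1/S),\qquad h_j(v_{0j})=U_j(\xi)h_0(v_{0j})+O(1/S).
\]
The first relations say that $(h_1,\dots,h_m)$ is within $O(1/S)$ of the kernel of a fixed linear map. By Lemma~\ref{lem:glue}, it is thus within $O(1/S)$ of the restrictions of a single form of degree $r$. Let $h$ be the restriction of that form to $V_0$. Then
\[
h(x_j)=U_j(\xi)h_0(x_j)+O(1/S)\qquad(1\le j\le m).
\]
The $r$ equations with $j>r+2$ show that $h-h_0=y'Q_2+O(1/S)$ for some number $y'$. The others then read
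\[
h_0(x_j)=\frac{y'Q_2(x_j)}{e^{i\xi_j}-1}+O(1/S)\qquad(j\le r+2).
\]
Applying \eqref{eq:lag} to $h_0$, we find $y'\Delta(\xi)=O(1/S)$. The coefficients of $h_0$ are $O(|y'|+1/S)$, and $\varphi_\beta(f)=h_0(e_0)$. This proves (1).

\emph{Proof of (2).} By \eqref{eq:xi0} and partial fractions, the function
\[
\Delta_1(\xi)=2i\sum_{j=1}^{r+2}\frac{c_j}{(x_j-i)(e^{i\xi_j}-1)}
\]
takes the value $-2ih_*(i)/Q_1(i)\ne0$ at $\xi^0$. Put $y=-\Delta(\xi)/\Delta_1(\xi)$, which is $O(1/S)$. By \eqref{eq:lag} there is a polynomial $h$ of degree at most $r$ with
\[
(U_j(\xi)-1)h(x_j)=Q_2(x_j)\Big(1+\frac y{x_j-i}\Big)
\]
for $j\le r+2$. For $j>r+2$ both sides of this equation vanish. Moreover $h\to h_*$ as $\xi\to\xi^0$, so $|h(-i)|\ge c$ if the neighbourhood of $\xi^0$ is small.

Write $J=M+\beta-r$ and consider the forms
\[
\ell_0^Jh\ \text{ on }V_0,\qquad\ell_1^J(h+Q_2)+y\,\ell_1^{J-1}z_2Q_2\ \text{ on }V_1,\dots,V_m.
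\]
They would agree at each $v_{0j}$ if $u^J$ were equal to $U(\xi)$. So at the points $\gamma_0(s_{0j})$ they differ by $O(S^{-m})$. We remove these differences by adding on $V_0$ a form whose restriction to $\gamma_0$ is a polynomial of degree less than $m$ with coefficients $O(S^{-m})$.

Lemma~\ref{lem:glue} now gives a form $g$ of degree $M+\beta$. Since $y=O(1/S)$, it satisfies \eqref{eq:g} up to a constant factor. The coefficient of $s^r$ in $g\circ\gamma_0$ is $h(-i)+O(S^{-m})$. Apply Proposition~\ref{prop:loc}(2) and normalise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:domain}, only (c) remains. Put $\sigma=n-4$. Regarding a function as independent of $z'$ maps $A^p_{\sigma-\eta}(\Om_4)$ boundedly into $A^p_{-\eta}(\Om_n)$. By the sub-mean value inequality, restriction to $z'=0$ maps $A^p_\eta(\Om_n)$ boundedly into $A^p_{\sigma+\eta}(\Om_4)$. So suppose that $A^p_{\sigma-\eta}(\Om_4)\to A^p_{\sigma+\eta}(\Om_4)$ factors through a Banach lattice. It suffices to reach a contradiction when $\eta>0$ is small.

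Let $N$ be a large integer, $\tau=N^{-2r-6}$ and $S=\tau^{-5/2}$. Set
\begin{gather*}
\mathcal F=\{\nu\in\Z^{r+1}:|\nu_0|<2rN^2,\ |\nu_j|<2N\text{ for }1\le j\le r\},\\
\Lambda=\{\nu\in\mathcal F:\nu_0=\nu_1^2+\dots+\nu_r^2\},\qquad
\xi(\nu)=\xi^0+\tau^2\nu_0\mathbf y_0+\tau\sum_{j=1}^r\nu_j\mathbf y_j.
\end{gather*}
By \eqref{eq:parab}, $\Delta(\xi(\nu))=\tau^2(\nu_1^2+\dots+\nu_r^2-\nu_0)+O(\tau^3N^3)$ on $\mathcal F$. Therefore
\begin{equation}\label{eq:gap}
S|\Delta(\xi(\nu))|\le1\ \text{ on }\Lambda,\qquad S|\Delta(\xi(\nu))|\ge\tfrac12N^{r+3}\ \text{ on }\mathcal F\setminus\Lambda.
\end{equation}

By \eqref{eq:dense} there is $\boldsymbol\beta=(\beta_0,\dots,\beta_r)\in\Z^{r+1}$ with $|\boldsymbol\beta|\le N^C$ such that $u^{\beta_0}$ is within $N^{-3}S^{-m}$ of $U(\tau^2\mathbf y_0)$, and $u^{\beta_j}$ is within the same distance of $U(\tau\mathbf y_j)$ for $j\ge1$. Likewise, for a large constant $C_3$, there is an integer $M\in[N^{C_3},2N^{C_3}]$ with $u^{M-r}$ within that distance of $U(\xi^0)$. If $C_3$ is large enough, then $S\le M$, and for all $\nu\in\mathcal F$,
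\[
|\nu\cdot\boldsymbol\beta|\le M^{1/4},\qquad|u^{M+\nu\cdot\boldsymbol\beta-r}-U(\xi(\nu))|\le S^{-m}.
\]
So Proposition~\ref{prop:fun} applies to each $\beta=\nu\cdot\boldsymbol\beta$. Note that $k\le N^C$.

Let $b$ be the product of Fej\'er kernels on $\T^{r+1}$ with spectrum $\mathcal F$. Then $0\le\hat b\le1$, $\sum_{\nu\in\Lambda}\hat b(\nu)\ge cN^r$ and $\|b\|_{L^{p'}}\le CN^{(r+2)/p}$. Put $\chi_\nu=\hat b(\nu)\varphi_{\nu\cdot\boldsymbol\beta}$. We bound the sum of $e^{i\nu\cdot x}\chi_\nu$ over $\mathcal F$ by \eqref{eq:mult}. We then remove the $O(N^{r+2})$ terms outside $\Lambda$ using Proposition~\ref{prop:fun}(1) and \eqref{eq:gap}. For $x\in\T^{r+1}$ this gives
\[
\Big|\sum_{\nu\in\Lambda}e^{i\nu\cdot x}\chi_\nu(f)\Big|\le C\bigg(\Big(\int_\T|b(x+\vartheta\boldsymbol\beta)|^{p'}d\vartheta\Big)^{1/p'}+1\bigg)k^\eta\|f\|_{\sigma+\eta}.
\]
By H\"older's inequality and Fubini's theorem,
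\[
\int_{\T^{r+1}}\Big\|\sum_{\nu\in\Lambda}e^{i\nu\cdot x}\chi_\nu\Big\|_{(A^p_{\sigma+\eta})^*}dx\le Ck^\eta N^{(r+2)/p}.
\]
On the other hand, for $\nu\in\Lambda$, Proposition~\ref{prop:fun}(2) provides $f^\nu$ with $\chi_\nu(f^\nu)=\hat b(\nu)$ and $\|f^\nu\|_{\sigma-\eta}\le Ck^{C\eta}$. Theorem~\ref{thm:test} below now yields, for every $\varepsilon>0$ and all large $N$,
\[
N^r\le C_{\varepsilon,\eta}\,N^{\varepsilon+C\eta}\,N^{r/2}\,N^{(r+2)/p},
\]
with $C$ independent of $\eta$. Since $p>2(r+2)/r$, this is false when $\eta$ and $\varepsilon$ are small.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) The inclusion in Theorem~\ref{thm:main}(c) passes through $A^p(\Om)$, so the identity of $A^p(\Om)$ does not factor through a Banach lattice. The spaces $L^p$ and $\ell^p$ are Banach lattices, and a space with an unconditional basis is isomorphic to one.

(2) The sub-mean value inequality gives $K\le C\delta^{-2n}$, and $|f|^q\le C\delta^{-2n}\|f\|_{L^q}^q$ for holomorphic $f$. Hence, if $\varepsilon$ is small, multiplication by $K^\alpha$ maps $A^p_{-\eta}$ boundedly into $L^p$, and $A^q$ embeds in $A^p_\eta$. If $f\mapsto B(K^{-\alpha}f)$ were bounded from $L^p$ to $L^q$, the inclusion $A^p_{-\eta}\to A^p_\eta$ would factor through $L^p$.

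(3) An equivalent norm on $H^p(\Om_n)$ is the supremum of the $L^p$ norms on the level sets of $\rho+|z'|^2$ near the boundary. Integrating first over spheres in $z'$, we see that the functions independent of $z'$ form a copy of $A^p_{n-5}(\Om_4)$. Averaging over these spheres projects onto it. The proof above works for every $\sigma\ge0$, and in particular for $\sigma=n-5$.
\end{proof}

\section{A version of the Gordon--Lewis test}\label{S5}

It remains to prove the test used above. The argument is that of Gordon and Lewis \cite{GL}, in the form in which Pisier \cite{Pi} applied it to translation-invariant spaces.

\begin{theorem}\label{thm:test}
Let $X$ be a closed subspace of an $L^p$ space, $2\le p<\infty$, and suppose that $I:X\to Y$ factors through a Banach lattice. For every $r\ge1$ and $\varepsilon>0$ there is a constant $C$ with the following property. If $\Lambda$ is a set of points $\nu\in\Z^{r+1}$ with $\nu_0=\nu_1^2+\dots+\nu_r^2$ and $|\nu_j|\le2N$ for $j\ge1$, then for all $f^\nu\in X$ and $\chi_\nu\in Y^*$,
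\[
\Big|\sum_{\nu\in\Lambda}\chi_\nu(If^\nu)\Big|\le CN^\varepsilon\Big(\sum_{\nu\in\Lambda}\|f^\nu\|^2\Big)^{1/2}\int_{\T^{r+1}}\Big\|\sum_{\nu\in\Lambda}e^{i\nu\cdot x}\chi_\nu\Big\|\,dx.
\]
\end{theorem}

\begin{proof}
Let $q=2(r+2)/r$. Bourgain and Demeter \cite[Theorem~2.4]{BD} proved that $\|h\|_{L^q}\le C_\varepsilon N^\varepsilon\|h\|_{L^2}$ for every $\varepsilon>0$ and every trigonometric polynomial $h$ with spectrum in $\Lambda$. As $q>2$, H\"older's inequality turns this into
\begin{equation}\label{eq:BD}
\Big(\sum|a_\nu|^2\Big)^{1/2}\le C_\varepsilon N^\varepsilon\int_{\T^{r+1}}\Big|\sum a_\nu e^{i\nu\cdot x}\Big|\,dx\qquad(a_\nu\in\C).
\end{equation}

Write $I=BA$, with $A:X\to Z$, $B:Z\to Y$ and $Z$ a Banach lattice. We use two facts from \cite[\S1.d]{LT}, applied to real and imaginary parts. First, an inequality between continuous positively homogeneous functions of finitely many scalars remains true for elements of a Banach lattice. Second, for $z_\nu\in Z$ and $z_\nu^*\in Z^*$,
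\begin{equation}\label{eq:CS}
\Big|\sum z_\nu^*(z_\nu)\Big|\le\Big\|\Big(\sum|z_\nu|^2\Big)^{1/2}\Big\|_Z\,\Big\|\Big(\sum|z_\nu^*|^2\Big)^{1/2}\Big\|_{Z^*}.
\end{equation}

Take $z_\nu=Af^\nu$ and $z_\nu^*=B^*\chi_\nu$. Khintchine's inequality, first in $Z$ and then in $L^p$, gives
\[
\Big\|\Big(\sum|z_\nu|^2\Big)^{1/2}\Big\|_Z\le C\|A\|\,\mathbb E\Big\|\sum\pm f^\nu\Big\|\le C\|A\|\Big(\sum\|f^\nu\|^2\Big)^{1/2},
\]
where the last step uses $p\ge2$. Similarly \eqref{eq:BD}, with the integral approximated by Riemann sums, gives
\[
\Big\|\Big(\sum|z_\nu^*|^2\Big)^{1/2}\Big\|_{Z^*}\le C_\varepsilon N^\varepsilon\|B\|\int_{\T^{r+1}}\Big\|\sum e^{i\nu\cdot x}\chi_\nu\Big\|\,dx.
\]
Substituting both bounds into \eqref{eq:CS} proves the theorem.
\end{proof}

\end{document}
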